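\documentclass[12pt]{amsart}
\usepackage{amssymb}
\makeatletter
\@addtoreset{equation}{subsection}
\makeatother
\renewcommand{\theequation}{\thesubsection.\arabic{equation}}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\ep}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Wr}{\operatorname{Wr}}
\newcommand{\rk}{\operatorname{rk}}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{conjecture}[subsection]{Conjecture}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}

\title[Picard numbers of log semi-Fano varieties]
{Boundedness of Picard numbers of Calabi--Yau and log semi-Fano varieties}
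\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Picard number of an $\ep$-lc pair with nef anti-log canonical divisor is bounded in terms of $\ep$ and the dimension. In particular, Calabi--Yau varieties of each dimension have bounded Picard number.
\end{abstract}

\tableofcontents

\section{Introduction}

Prokhorov and Shokurov based their theorem on complements on the Borisov--Alexeev conjecture: $\ep$-lt log semi-Fano varieties of Fano type are bounded \cite[Conjecture 1.1]{PS}. That conjecture is now a theorem of Birkar \cite{B2}. They also asked how far the Fano type condition can be weakened \cite[Remark 1.2]{PS}. It cannot be omitted, because projective K3 surfaces are unbounded. The following consequence of boundedness, however, should need no such condition.

\begin{conjecture}\label{conj}
Fix an integer $d$ and a real number $\ep>0$. Let $(X,B)$ be a projective $\ep$-lc pair of dimension $d$, where $B$ is a $\QQ$-boundary and $-(K_X+B)$ is nef. Then the Picard number $\rho(X)$ is bounded in terms of $d$ and $\ep$.
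\end{conjecture}

In dimension two this follows from the work of Alexeev \cite{Al}. For rationally connected $X$ it follows from \cite[Theorem 1.6]{B4}. At the other extreme it contains the old question whether Calabi--Yau threefolds have bounded Picard number. For these, Nikulin and Shokurov obtained a bound when there are no small rays and no nonzero nef classes of cube zero \cite{Ni}, and the fibred case is treated in \cite{EFGMS}. Recently K.~Xu \cite{Xu} settled the case of finitely many flop chambers, and one further case modulo a conjecture on Anosov groups. For hyperk\"ahler manifolds see \cite{FWZ}.

We prove the following.

\begin{theorem}\label{main}
Conjecture \ref{conj} holds in every dimension.
\end{theorem}

The essential case is that of a numerically trivial canonical divisor, where $\ep$ plays no role.

\begin{theorem}\label{main0}
For every $d$ there is a constant $\rho_d$ such that $\rho(X)\le\rho_d$ for every projective klt variety $X$ of dimension $d$ with $K_X\equiv0$.
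\end{theorem}

\begin{corollary}\label{cor-kahler}
The second Betti number of a compact K\"ahler manifold with vanishing real first Chern class is bounded in terms of its dimension.
\end{corollary}

\begin{proof}
A finite \'etale cover is a product of a torus, of simply connected projective manifolds with $b_2=\rho$, and of irreducible symplectic manifolds \cite{Be}. Each of the latter has a projective deformation with $\rho=b_2-2$ \cite{Hu}. Apply Theorem \ref{main0}.
\end{proof}

Hu, Liu and Shen, following \cite{OAI}, bounded $h^1(X,T_X)$ for smooth projective $X$ with $K_X\equiv 0$, and $b_3(X)$ in dimension three \cite[Corollary 1.4]{HLS}. So the numbers of K\"ahler moduli and of complex moduli of Calabi--Yau manifolds are both bounded in each dimension. In dimension three all Betti numbers are bounded.

\begin{corollary}\label{cor-pairs}
Fix $d$ and a set $\Phi\subset[0,1]\cap\QQ$ satisfying the descending chain condition. Let $(X,B)$ be a projective klt pair of dimension $d$ with $K_X+B\equiv0$ and with multiplicities in $\Phi$. Then $\rho(X)$, the number of components of $B$, and the number of exceptional divisors of discrepancy $\le0$ are bounded in terms of $d$ and $\Phi$.
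\end{corollary}

\begin{proof}
The pair is $\ep$-lc for some $\ep=\ep(d,\Phi)>0$ \cite[Lemma 2.48]{B1}. Apply Theorem \ref{main} to a crepant $\QQ$-factorial terminal model. On this model the sum of the multiplicities is at most $d+\rho$ \cite[Corollary 1.3]{BMSZ}.
\end{proof}

\begin{remark}
Toric pairs show that $\ep$ is needed in Theorem \ref{main}. The proof does not use abundance. It gives no bound on the degree of a polarization, and it does not settle the effective adjunction conjecture \cite[(7.13.3)]{PS}.
\end{remark}

The proof is outlined in \ref{outline}. Several of its ideas have earlier sources. Hodge norms on $X\times X$, with the polarization of one factor tending to infinity, are used in \cite{OAI} and \cite{HLS} to bound the transcendental part of the middle cohomology. That part restricts to zero on every proper subvariety. Divisor classes do not, and most of our work is caused by this difference. Determinants of sections are combined with the theorem of Campana and P\u aun in \cite{HLS}. A fixed point theorem is applied to exceptional divisors in \cite{Xu}. The differentiation of families of divisors goes back to \cite{EKL}.

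\section{Preliminaries}

\subsection{Notation}
We work over $\CC$ and use the standard language of the minimal model program (MMP). The log discrepancy of a divisorial valuation $w$, taken with zero boundary, is $A(w)$. We write $D\preceq D'$ if $D'-D$ is pseudoeffective, and we often omit pull-backs. The Seshadri constant of an ample divisor $L$ at a smooth point $x$ is $\sigma(L,x)$. The letters $C$ and $c$ denote positive constants which may change from line to line. They depend only on the dimension, and in Sections \ref{sec-diag}--\ref{sec-end} also on a number $\eta$.

\subsection{}\label{cy}
A \emph{CY variety} is a projective variety with canonical singularities and $K\sim0$. Let $X$ be a $\QQ$-factorial CY variety of dimension $n\ge2$. Every big divisor $L$ on $X$ is equivalent to a multiple of a klt boundary. By \cite{BCHM}, $L$ has an ample model $(\bar X,\bar L)$, and $\bar X$ is again CY. The big cone has a locally finite polyhedral decomposition, and $\vol$ is a polynomial on each chamber. A general big movable class is ample on a small $\QQ$-factorial modification of $X$.

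For a divisor $D$ with birational transform $\bar D$, put $\deg_LD=\bar L^{n-1}\cdot\bar D$. By \cite{BFJ}, $\vol$ is of class $C^1$ on the big cone, with derivative $n\deg_LD$ in the direction $D$. For big $D$ we have
\begin{equation}\label{KT}
\deg_LD\ge\vol(L)^{(n-1)/n}\vol(D)^{1/n}.
\end{equation}
For big $L$, the symbol $\sigma(L,x)$ means the moving Seshadri constant. It equals $\sigma(\bar L,x)$ if $x$ is not in the augmented base locus, and it is $0$ otherwise. It is continuous in $L$ \cite{ELMNP}.

\subsection{}\label{known}
We use the following results.
\begin{enumerate}
\item (\cite{Mi}) On a CY variety, the restriction of $\Omega^1$ to a general complete intersection curve of sufficiently large multiples of an ample divisor is semistable of degree $0$.
\item (\cite[Theorem 1.3]{CP}) If $Y$ is smooth and projective and $K_Y$ is pseudoeffective, then every torsion-free quotient of $(\Omega_Y^1)^{\otimes q}$ has pseudoeffective determinant.
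\item (\cite[Corollary 1.4]{B3}) There is $m=m(n)$ such that $|mG|$ is birational for every big integral Weil divisor $G$ on an $n$-dimensional CY variety.
\end{enumerate}

\begin{lemma}\label{mmp}
Let $(W,\Delta)$ be a projective $\QQ$-factorial klt pair of dimension $d$. Let $H$ be a semiample $\QQ$-divisor such that $N=K_W+\Delta+H$ is big. Let $F$ be a closed subset which meets the stable base locus of $N$. Then there is a curve $\ell$ meeting $F$ such that
\[
H\cdot\ell<2d,\qquad (K_W+\Delta)\cdot\ell\ge-2d,
\]
and $N\cdot\ell<0$ if $\ell\subset F$.
\end{lemma}

\begin{proof}
Take $H$ general and run an $N$-MMP with scaling. It ends with a semiample divisor \cite{BCHM}. Hence there is a first step, on a model $W_i$, whose exceptional locus meets $F$. Let $\ell_i$ be a contracted curve which meets $F$, and let $\ell\subset W$ be its birational transform. The negativity lemma gives
\[
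H_i\cdot\ell_i\ge H\cdot\ell\ge0,\qquad N\cdot\ell\ge N_i\cdot\ell_i.
\]
So the ray is $(K_{W_i}+\Delta_i)$-negative. By \cite{Ka} the exceptional locus is covered by curves with $(K_{W_i}+\Delta_i)\cdot\ell_i\ge-2d$, and we choose $\ell_i$ among them. The two inequalities follow, because $N_i\cdot\ell_i<0$. If $\ell\subset F$, then $N\cdot\ell=N_i\cdot\ell_i$.
\end{proof}

\begin{corollary}\label{relative}
Let $(W,\Delta)$ be as above and let $p\colon W\to X$ be a morphism onto a projective variety. Assume that $K_W+\Delta$ is $\QQ$-effective and big over $X$. Let $L$ be ample on $X$, and let $U\subset X$ be an open set such that all curves meeting $U$ have $L$-degree $\ge\eta$, where $\eta\in\QQ_{>0}$. Put $N=K_W+\Delta+\frac{2d}{\eta}p^*L$. Then, for sufficiently divisible $k$, the global sections of $kN$ have the same fixed part over $U$ as the local sections over $U$, on every resolution of $W$.
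\end{corollary}

\begin{proof}
Replace $W$ with a minimal model over $X$. Apply Lemma \ref{mmp} to a fibre $F$ over $U$. The curve $\ell$ would have $p^*L\cdot\ell<\eta$, so it would lie in $F$, where $N$ is nef. Hence the stable base locus misses $F$.
\end{proof}

\section{Leading forms and Wronskians}\label{sec-forms}

\subsection{}\label{forms}
Let $X$ be a CY variety of dimension $n\ge2$, let $L$ be an ample $\QQ$-divisor, and put $v=L^n$. For a smooth point $x$, let $I^m_j(x)\subset\Sym^jT_x^*$ be the space of leading forms of degree $j$ of the sections of $mL$.

Now let $x$ be very general. Put $\tau(L)=\sup\{j/m\mid I^m_j(x)\ne0\}$. For $t>0$ let $Z_t\subset T_x$ be the common zero set of all $I^m_j(x)$ with $j\ge tm$, and let $T_t(L)$ be its linear span. The construction can be made at the generic point. So the $T_t(L)$ form an increasing chain of saturated subsheaves of $T_X$.

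The same definitions apply to a big $\QQ$-divisor, and they agree with those on its ample model. The function $\tau$ is homogeneous and concave, so it extends continuously to the big cone. Multiplication by a section which does not vanish at $x$ gives
\begin{equation}\label{interleave}
T_t(L)\subset T_{2t}(L')\quad\text{if $2L-L'$ is big.}
\end{equation}

\begin{lemma}\label{derive}
Let $x$ be very general.
\begin{enumerate}
\item If $t>\sigma(L,x)$, in particular if $t>v^{1/n}$, then $T_t\ne0$.
\item Take a basis of $T_x$ whose first $r$ vectors lie in $Z_t$. Then every form in $I^m_j(x)$ has degree $<tm$ in each of the first $r$ coordinates.
\item $v\le n!\,\sigma(L,x)\,\tau(L)^{n-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
A curve of degree less than $t$ times its multiplicity at $x$ lies in the zero set of every section of $mL$ of order $\ge tm$. This gives (i).

Differentiating a family of sections with respect to $x$, we see that partial derivatives map $I^m_j(x)$ to $I^m_{j-1}(x)$. Put $k=\lceil tm\rceil$ and let $f\in I^m_j(x)$, $j\ge k$. All derivatives of $f$ of order $j-k$ vanish at any $e\in Z_t$. Hence $\partial_e^kf=0$, which is (ii).

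For $t>\sigma(L,x)$ we get $h^0(mL)\le(tm+1)(\tau m+1)^{n-1}$. This gives (iii).
\end{proof}

Put $\lambda=4n^3+16$ and $M=2n\lambda^n$.

\begin{proposition}\label{unbalanced}
Assume that $\tau(L)>Mv^{1/n}$. Then there is $t$ such that $\mathcal T=T_t(L)=T_{4t}(L)$ is a nonzero proper subsheaf of $T_X$ and
\[
-c_1(\mathcal T)\cdot L^{n-1}\le v^{(n-1)/n}.
\]
\end{proposition}

\begin{proof}
By Lemma \ref{derive} the sheaves $T_t$ are nonzero and proper for $t=2\lambda^iv^{1/n}$, $0\le i\le n$. So $T_t=T_{\lambda t}$ for one of these values. Call this sheaf $\mathcal T$ and put $d=-c_1(\mathcal T)\cdot L^{n-1}$.

Take a very general curve $\Gamma$ as in \ref{known}(i), and normalize degrees so that $L\cdot\Gamma=v$. Let $\mathcal N\subset\Omega=\Omega^1|_\Gamma$ be the annihilator of $\mathcal T$. It has degree $-d\le0$. Let $\mathcal Q=\mathcal N/\mathcal F$ be its last Harder--Narasimhan quotient. Since $\Omega$ is semistable of degree $0$,
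\[
\mu_{\max}(\mathcal F)\le0,\qquad \mu(\mathcal Q)\le-d/n,\qquad \mu_{\max}(\Omega/\mathcal N)\le d.
\]

Filter the trivial bundle $H^0(mL)\otimes\OO_\Gamma$ lexicographically. Use first the order $j$ of vanishing at the moving point of $\Gamma$. Then use the least number $a$ of factors from $\mathcal F$ in the leading form, and then the least number $b$ of factors from $\mathcal Q$. The graded pieces are subsheaves of
\[
\Sym^a\mathcal F\otimes\Sym^b\mathcal Q\otimes\Sym^{j-a-b}(\Omega/\mathcal N)\otimes\OO(mL).
\]
By Lemma \ref{derive}(ii), a nonzero piece has $j-a-b\le ntm$. The degrees of the pieces add up to zero. So, if $\bar b$ is the mean value of $b$, weighted by ranks, then
\begin{equation}\label{mean}
0\le mv-\bar b\,d/n+ntm\,d.
\end{equation}

At a very general point of $\Gamma$, the annihilator of $\mathcal F$ strictly contains $T_{\lambda t}$. Hence, for some $m$, there is a section with $a=0$ and $j\ge\lambda tm$. It has $b\ge(\lambda-n)tm$. Refine the filtration to a valuation with one-dimensional leaves. Then $b/m$ becomes a nonnegative linear function on an Okounkov body of $L$ \cite{LM}. The mean of such a function on an $n$-dimensional convex body is at least its maximum divided by $n+1$. Thus $\lim\bar b/m\ge(\lambda-n)t/(n+1)$. Now \eqref{mean} and the choice of $\lambda$ give $td\le v$.
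\end{proof}

\begin{lemma}\label{jets}
Let $x$ be any smooth point and let $k>4n$. If the codimension of $I_k^m(x)$ in $\Sym^kT_x^*$ is less than $\dim\Sym^{\lfloor k/8n\rfloor}T_x^*$, then $\sigma(L,x)\ge k/(4nm)$.
\end{lemma}

\begin{proof}
Put $i=\lfloor k/8n\rfloor$. For any linear form $l\ne0$, the space $I^m_k(x)$ meets $l^{k-i}\Sym^iT_x^*$ nontrivially. So it has multiplicity $\le i$ at every point of the exceptional divisor $E$ of the blowup $Y\to X$ of $x$. Let $D$ be $4n/k$ times the birational transform of a general member of $|mL|$ of multiplicity $k$ at $x$. Then $(Y,D)$ is klt near $E$, and
\[
K_Y+D\sim_\QQ aL-(3n+1)E,\qquad a=4nm/k.
\]

On a log resolution, replace the negative multiplicities of the crepant boundary by $0$, and those which are $\ge1$ by $1/2$. Let $(W,\Delta)$ be a minimal model of this pair over $Y$. Then $K_W+\Delta=K_Y+D-G$, where $G\ge0$ misses the preimage $F$ of $E$.

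Apply Lemma \ref{mmp} with $H=2naL$. The divisor $N$ is nef on $F$. A curve $\ell\not\subset F$ which meets $F$ and has $H\cdot\ell<2n$ satisfies $(K_W+\Delta)\cdot\ell<1-(3n+1)<-2n$. So the curve of the lemma does not exist. Hence $(2n+1)aL-(3n+1)E$ has no stable base points on $E$, and $\sigma(L,x)\ge1/a$.
\end{proof}

\subsection{Wronskians}\label{wronskian}
Let $s_1,\dots,s_h$ be a basis of $H^0(mL)$. Put $q=\sum_jj\dim I^m_j(x)$ for general $x$, so that $q\le hm\tau(L)$. On a resolution of $X$, the top exterior power of the jets of the $s_i$ lies in the $q$-th step of the filtration by total order. Its leading term is a nonzero section
\[
\Wr\in H^0\bigl((\Omega^1)^{\otimes q}\otimes\OO(hmL)\bigr).
\]
The local components of $\Wr$ are linear combinations of determinants $\det(\partial^{\alpha_i}s_l)$ with $\sum|\alpha_i|=q$.

Suppose that the pull-back of $\Wr$ to a resolution $Y$ vanishes on an effective divisor $F$. Then
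\begin{equation}\label{wr}
F\preceq hmL+qK_Y.
\end{equation}
Indeed, $\Wr$ gives a nonzero map $T_Y^{\otimes q}\to\OO(hmL-F)$. Since $T_Y\otimes\OO(K_Y)$ is a quotient of $(\Omega^1_Y)^{\otimes(n-1)}$, we can apply \ref{known}(ii).

\begin{proposition}\label{light}
There is $\eta_0=\eta_0(n)>0$ with the following property. Assume that $\tau(L)<2Mv^{1/n}$. Call a prime divisor $\Gamma\subset X$ \emph{light} if $\sigma(L,x)<\eta_0v^{1/n}$ at its very general point $x$. Then
\[
\sum_{\Gamma\ \mathrm{light}}L^{n-1}\cdot\Gamma\le Cv^{(n-1)/n}.
\]
\end{proposition}

\begin{proof}
By Lemma \ref{derive}(iii) there is $\delta=\delta(n)>0$ such that, for large divisible $m$, the sections of $mL$ separate jets of order $m'=\delta v^{1/n}m$ at a general point. Put $\eta_0=\delta/8n$.

Let $x$ be a very general point of a light divisor $\Gamma$. Let $d_k\ge0$ be the difference between the ranks of the $k$-jet map at a general point and at $x$. By Lemma \ref{jets}, $I^m_k(x)$ has codimension $\ge cm'^{\,n-1}$ for $m'/2\le k\le m'$. Hence $d_k\ge cm'^{\,n}$ for $3m'/4\le k\le m'$. Using a basis adapted to the orders of vanishing at $x$, we find
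\[
\ord_\Gamma\Wr=\ord_x\Wr\ge\sum_jj\dim I^m_j(x)-q=\sum_kd_k\ge cm'^{\,n+1}.
\]
Intersect \eqref{wr} with $L^{n-1}$ and use $h\le Cvm^n$.
\end{proof}

\section{General reduction}\label{sec-red}

\subsection{Setup}\label{setup}
From now on $X$ is a $\QQ$-factorial terminal CY variety of dimension $n\ge2$ with $h^1(\OO_X)=0$. Small $\QQ$-factorial modifications of $X$ have the same properties and the same Picard number. We say that $X$ is \emph{indecomposable} if $c_1(\mathcal T)\not\equiv0$ for every nonzero proper saturated subsheaf $\mathcal T\subset T_X$.

\begin{lemma}\label{reduce}
To prove Theorems \ref{main} and \ref{main0}, it is enough to bound $\rho(X)$ in terms of $n$ for indecomposable $X$ as in \ref{setup}.
\end{lemma}

\begin{proof}
A klt variety with $K\equiv0$ has a finite quasi-\'etale cover which is a product of an abelian variety and of irreducible Calabi--Yau or symplectic varieties $X_i$ \cite[Theorem 1.5]{HP}. The $X_i$ are CY varieties with $h^1(\OO)=0$ and stable tangent sheaf \cite{GGK}. So their $\QQ$-factorial terminal models are as in \ref{setup} and are indecomposable. The Picard number does not decrease under surjective pull-back, and it is additive for this product. This gives Theorem \ref{main0}.

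A pair as in Conjecture \ref{conj} has a finite quasi-\'etale cover $X'$ which is a locally constant fibration of pairs over a klt variety $Y$ with $K_Y\equiv0$, with rationally connected fibre $F$ \cite[Theorem 1.1]{MW}. The pair induced on $F$ is $\ep$-lc, and its anti-log canonical divisor is nef. By \cite[Theorem 1.6]{B4}, $F$ is bounded up to isomorphism in codimension one, so $\rho(F)$ is bounded. Finally, $\rho(X')\le\rho(Y)+\rho(F)$ because $h^1(\OO_F)=0$.
\end{proof}

\begin{definition}
Let $\eta$ be a positive rational number. An ample $\QQ$-divisor $L$ on $X$ is \emph{$\eta$-regular} if $L^n<2$ and the open set
\[
U=\{x\in X_{\mathrm{reg}}\mid\sigma(L,x)>\eta\}
\]
has complement of codimension $\ge2$.
\end{definition}

\subsection{Outline of the proof}\label{outline}
Suppose that no model of $X$ has a regular divisor. By Section \ref{sec-forms}, every big class $L$ then comes with a nonzero pseudoeffective integral divisor of bounded normalized degree. We subtract these divisors from a fixed ample class. Brouwer's theorem then produces a big integral divisor of bounded volume, and so $X$ is birationally bounded (Proposition \ref{dichotomy}).

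If a regular divisor exists, we construct two nef classes of bounded degree on a model of $X\times X$. Over the points of codimension $\le1$ of the first factor, their difference is exactly the exceptional divisor over the diagonal (Section \ref{sec-diag}). The Hodge--Riemann relations then show that the movable classes near $L$ cannot contain many orthogonal directions of definite length (Section \ref{sec-hr}). If $\rho(X)$ is large, this contradicts the concavity of the volume (Section \ref{sec-end}).

\begin{proposition}\label{dichotomy}
There is $\eta=\eta(n)>0$ with the following property. If $X$ is indecomposable, then either $\rho(X)\le C$, or a small $\QQ$-factorial modification of $X$ has an $\eta$-regular divisor.
\end{proposition}

\begin{proof}
Let $L$ be a big real class and put $v=\vol(L)$. Define light divisors for $L$ as in Proposition \ref{light}, using moving Seshadri constants. We say that $L$ has
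\begin{itemize}
\item type I if $\tau(L)>Mv^{1/n}$;
\item type II if $\tau(L)<2Mv^{1/n}$ and there is a light divisor.
\end{itemize}
Both conditions are open. Suppose that some $L$ has neither type. Add a small general ample class to make $L$ rational, and rescale it so that $1\le\vol(L)<2$. Its augmented base locus contains no divisor. So it is ample on a small modification, and it is $\eta$-regular for any rational $\eta\le\eta_0/2$. Hence we may assume that every big class has type I or II.

\smallskip
\emph{Step 1.} We cover the big cone by open sets $O$ and attach to each of them a nonzero pseudoeffective integral class $q_O$.

Let $L$ have type II. Take a light divisor $\Gamma$ and a neighbourhood $O$ of $L$ on which $\Gamma$ is light and $\tau<2M\vol^{1/n}$. Put $q_O=\Gamma$.

Let $L$ have type I. Take rational classes $L_k\to L$, and apply Proposition \ref{unbalanced} to their ample models. We get sheaves $\mathcal T_k=T_{t_k}(L_k)=T_{4t_k}(L_k)$. By \eqref{interleave},
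\begin{equation}\label{chain}
\mathcal T_k=T_{2t_k}(L')
\end{equation}
for every rational $L'$ such that $2L'-L_k$ and $2L_k-L'$ are big. So, passing to a subsequence, we may assume that $\mathcal T_k=\mathcal T$ is constant. Put $q_O=-c_1(\mathcal T)$. This class is pseudoeffective by \ref{known}(ii), and it is nonzero because $X$ is indecomposable. Choose the neighbourhood $O$ of $L$ so small that $\deg_{L'}q_O\le2\vol(L')^{(n-1)/n}$ and $2L'-L''$ is big for all $L',L''\in O$.

Consider finitely many of the sets $O$ with a common point $L$. By \eqref{chain}, the sheaves attached to those of type I belong to a single chain. So there are at most $n-1$ of them. The divisors attached to those of type II are light for $L$. Proposition \ref{light} applies to them by continuity, since divisors contracted on the ample model have degree $0$. Hence the sum $G_1$ of the distinct classes $q_O$ satisfies
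\begin{equation}\label{total}
\deg_LG_1\le C\vol(L)^{(n-1)/n}.
\end{equation}

\smallskip
\emph{Step 2.} Fix an ample class $L_0$ and a small number $u>0$. The set
\[
\mathcal K=\{L\text{ big}\mid L\preceq L_0,\ \vol(L)\ge u\}
\]
is compact and convex. Take a finite partition of unity $\psi_O$ on $\mathcal K$ subordinate to our cover, and put $\Psi(L)=\sum\psi_O(L)q_O$. This is a nonzero pseudoeffective class. The ray $L_0-t\Psi(L)$, $t\ge0$, contains exactly one class of volume $u$, and this class depends continuously on $L$. By Brouwer's theorem there is $L$ such that
\[
\vol(L)=u,\qquad L_0=L+\sum a_Oq_O,\qquad a_O>0,
\]
where the sum is taken over distinct classes $q_O$ with $L\in O$.

The $L_0$-degrees of nonzero pseudoeffective integral classes are bounded from below. So the $a_O$ are bounded by a constant which depends on $X$ and $L_0$, but not on $u$. By \eqref{total}, $\deg_LL_0=O(u^{(n-1)/n})$ as $u\to0$.

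Write $L=P+N$ for the divisorial Zariski decomposition on $X$. The intersection numbers of $L_0$ with the pull-back of $\bar L$ form a log-concave sequence. Therefore
\[
P\cdot L_0^{n-1}\le(\deg_LL_0)^{n-1}/u^{n-2}=O(u^{1/n}).
\]
Thus for small $u$ the class $L_0-P=N+\sum a_Oq_O$ is big. So is the integral class $G=N_{\mathrm{red}}+\sum q_O$. The components of $N$ have degree $0$. Hence \eqref{total} and \eqref{KT} give $\vol(G)\le C$.

By \ref{known}(iii), $X$ is birational to a projective variety of bounded degree. So it is birational to a smooth projective variety $Y$ with $\rho(Y)\le C$. As $X$ is a $\QQ$-factorial minimal model, $Y\dashrightarrow X$ is a birational contraction, and $\rho(X)\le\rho(Y)$.
\end{proof}

\section{Linear systems on the square}\label{sec-diag}

\subsection{Notation}\label{regular}
In this section and the next one, $L$ is an $\eta$-regular divisor on $X$. We freely remove from $U$ closed subsets of codimension $\ge2$. Note that $L^n\ge\eta^n$, that $\tau(L)\le C$, and that $L^{n-1}\cdot\Gamma\ge\eta^{n-1}$ for every prime divisor $\Gamma$. In particular, effective divisors of bounded degree have bounded multiplicities.

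Let $L_1,L_2$ be the pull-backs of $L$ to $X\times X$. The words ``over $U$'' refer to the first projection. The letter $E$ denotes the exceptional divisor of the blowup of the diagonal in $U\times X$, and also its total transforms.

\begin{lemma}\label{move}
Let $D\ge0$ be a $\QQ$-divisor on $X$ with $\lfloor D\rfloor=0$. For some $k$, there is a linear system in $|k(D+\frac{2n}\eta L)|$ without fixed components whose members $kD'$ satisfy
\[
w(D')\ge w(D)-A(w)
\]
for all divisorial valuations $w$ of $X$. The same inequality holds on $U\times X$ for the pull-backs from the second factor.
\end{lemma}

\begin{proof}
Let $B_Y$ be the crepant pull-back of $D$ to a log resolution $Y$. Obtain $\Delta$ from $B_Y$ by replacing the negative multiplicities with $0$, and those which are $\ge1$ with $1/2$. Apply Corollary \ref{relative} to $(Y,\Delta)\to X$. We get a system without fixed components on $X$ whose members satisfy $D'\ge B_Y-\Delta$ on $Y$. Since $(Y,\Delta)$ is klt, $w(B_Y)-w(\Delta)\ge w(D)-A(w)$.
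\end{proof}

The next lemma shows that a single linear system without fixed components dominates the bad singularities of all members of $|mL|$.

\begin{lemma}\label{dominate}
There are constants $C_0,C_1$ with the following property. For every large divisible $m$ there is an effective exceptional $\QQ$-divisor $G_0$ on a resolution of $X$ such that $C_1L-G_0$ is semiample and
\[
w(s)/m\le w(G_0)+C_0A(w).
\]
Here $\OO$ is the local ring of any point of $U$ of codimension $\le1$, the element $s\in\OO\otimes H^0(mL)$ has nonzero reduction, and $w$ is a divisorial valuation with centre on $\operatorname{Spec}\OO\times X$. The divisor $G_0$ is pulled back from the second factor.
\end{lemma}

\begin{proof}
Put $h=h^0(2mL)$ and $h'=h^0(mL)$, so that $h\le Ch'$. Form the Wronskian of $H^0(2mL)$ on a resolution of $X$. On a higher resolution $Y$, its components generate the ideal of a divisor $F$.

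The submodule $s\cdot H^0(mL)\otimes\OO$ is a direct summand of $H^0(2mL)\otimes\OO$. So we can compute $\Wr$, up to a unit, in a basis with $h'$ members divisible by $s$. A regular vector field lowers $w$ by at most $A(w)$. To see this, write it in terms of logarithmic vector fields along the divisor of $w$, using Cramer's rule. It follows that
\[
w(F)\ge h'w(s)-qA(w),\qquad q\le Chm.
\]

By \eqref{wr} there is an effective $\QQ$-divisor $D_0\sim_\QQ3hmL$ on $X$ whose pull-back to $Y$ is at least $F-qK_{Y/X}$. Then $w(D_0)\ge h'w(s)-2qA(w)$. The divisor $D_0/(h'm)$ has bounded degree, hence bounded multiplicities. Divide it by a constant to make them $<1$, and apply Lemma \ref{move}. Take for $G_0$ the fixed part of the resulting system on a resolution, multiplied by the same constant and divided by $k$.
\end{proof}

\subsection{}
Put $\delta=\eta/2$ and $a=n/\delta$. Fix $\theta>0$, depending only on $n$ and $\eta$, such that $1/\theta$ is an integer and
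\[
a\theta C_0\le1/2n,\qquad \theta C_1\le1/2.
\]

\begin{lemma}\label{count}
There are a constant $C_2$, a divisor $G_0$ as in Lemma \ref{dominate}, and a linear system $\Lambda\subset|k(C_2L_1+L_2)|$ of multiplicity $\ge\delta k$ along the diagonal, such that
\begin{equation}\label{orders}
w(\Lambda)/k\le\delta\,w(E)+\theta\bigl(w(G_0)+C_0A(w)\bigr)
\end{equation}
for every divisorial valuation $w$ whose centre lies over a point of $U$ of codimension $\le1$.
\end{lemma}

\begin{proof}
Take $m$ large and divisible. Let $\mathcal K_m\subset H^0(mL)\otimes\OO_U$ be the direct image of $m(L_2-\delta E)$. This divisor is ample over $U$. So $\mathcal K_m$ is a subbundle of corank $J=\binom{\delta m+n-1}{n}$, and it generates $m(L_2-\delta E)$. Moreover, $\rk\mathcal K_{\theta m}\ge\theta^nJ$. Fix an integer $b$ such that $(1+1/b)^n-1<\theta^n$.

\smallskip
\emph{Step 1.} Let $\mathcal H\subset H^0(bmL)\otimes H^0(mL)$ be the space of sections of multiplicity $\ge\delta m$ along the diagonal. Its codimension is at most
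\[
\sum_{j<\delta m}h^0\bigl(X_{\mathrm{reg}},\Sym^j\Omega^1\otimes\OO((b+1)mL)\bigr).
\]
Take a flag of general complete intersections of members of $|lL|$ which ends with a curve as in \ref{known}(i). Filter the sections by their orders $i_1,\dots,i_{n-1}$ along the flag. A graded piece consists of sections of a semistable bundle on the curve, of slope $((b+1)m-l\sum i_\nu)\,l^{n-1}L^n$. A semistable bundle of slope $\mu$ has no sections if $\mu<0$, and it has at most $(\mu+1)$ times its rank otherwise. Summing up, we bound the codimension of $\mathcal H$ by
\[
(1+o(1))\,J\,((b+1)m)^nL^n/n!.
\]
Therefore
\begin{equation}\label{average}
\dim\mathcal H/h^0(bmL)>\rk\mathcal K_m-\rk\mathcal K_{\theta m}.
\end{equation}

\smallskip
\emph{Step 2.} Let $\Gamma\subset X$ be a prime divisor with local ring $\OO$. Filter $H^0(bmL)$ by the order $j$ along $\Gamma$, with graded pieces $V_j$. Only $j\le Cm$ occur. The $j$-th graded piece of $\mathcal H$ lies in $V_j\otimes H^0(mL)$. Suppose that it spans a space of dimension $r_j$ over $\CC(\Gamma)$. Projecting to $r_j$ coordinates, we see that its dimension is at most $r_j\dim V_j$. Hence some $r_j$ exceeds the right-hand side of \eqref{average}. In the same way the rank of $\mathcal H$ over $\CC(X)$ exceeds it. So we can take $j=0$ for all but finitely many $\Gamma$.

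Take the sections of $\mathcal H$ of order $\ge j$ along $\Gamma\times X$, and remove $j(\Gamma\times X)$ from their divisors. Then add the pull-back from the first factor of a $\QQ$-divisor equivalent to $j\Gamma+CmL$ which does not contain $\Gamma$. It exists by Lemma \ref{move}, applied to $\Gamma/2$. We obtain $\QQ$-divisors in a class $m(C_2L_1+L_2)$ independent of $\Gamma$. Their local equations span a module which contains a direct summand $\mathcal W\subset\mathcal K_m\otimes\OO$ of corank less than $\rk\mathcal K_{\theta m}$. Let $\Lambda$ be spanned by common multiples of all these divisors, for $j=0$ and for the finitely many other $\Gamma$.

\smallskip
\emph{Step 3.} Let $w$ have its centre over the generic point of $\Gamma$. The case of the generic point of $X$ is the same, with $\OO=\CC(X)$. Choose a generator $s$ of $(1-\theta)m(L_2-\delta E)$ at the centre of $w$, with $s\in\mathcal K_{(1-\theta)m}\otimes\OO$. The map
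\[
\mathcal K_{\theta m}\otimes\OO\longrightarrow(\mathcal K_m\otimes\OO)/\mathcal W,\qquad s'\longmapsto ss',
\]
has a nonzero saturated kernel. So $ss'\in\mathcal W$ for some $s'$ with nonzero reduction. We have $w(s)\le\delta m\,w(E)$. Lemma \ref{dominate}, applied to $s'^{\,1/\theta}$, bounds $w(s')$. This gives \eqref{orders}.
\end{proof}

The system $\Lambda$ may have base components which dominate both factors. We remove them by adjunction.

\begin{proposition}\label{tube}
After shrinking $U$, there are a closed set $Z\subset X$ of codimension $\ge2$ disjoint from $U$, a resolution $W\to X\times X$, and a divisor $H=C_3L_1+aL_2$ with bounded $C_3$, such that:
\begin{enumerate}
\item over $U\times(X\setminus Z)$ the variety $W$ is the blowup of the diagonal;
\item there are semiample $\QQ$-divisors $P,P'\le H$ on $W$ such that, over $U$, we have $P'-P=E$ and $H-P'$ is supported over $U\times Z$.
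\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $k$ is large. Let $kD\in\Lambda$ be a general member, and take a log resolution $W_0$ of $\Lambda$ on which $E$ and $G_0$ are defined. Extend $E$ by taking its closure. Define $\Xi$ by
\[
K_{W_0}+\Xi=aD-E.
\]
After shrinking $U$, the inequality \eqref{orders} holds for all the components of $\Xi$ over $U$, except the moving part, whose multiplicity is small. Recall that $a\delta=n$ and $w(E)\le A(w)/n$. So the multiplicity in $\Xi$ of such a component $w$ is
\[
1-A(w)+a\,w(D)-w(E)\le1-\frac1{2n}+a\theta\,w(G_0).
\]
Let $\Delta$ be obtained from $\Xi$ by truncating the multiplicities to the interval $[0,1-1/2n]$. Then $(W_0,\Delta)$ is klt, and
\[
K_{W_0}+\Delta=aD-E+\Xi^--\Xi^+,\qquad \Xi^\pm\ge0.
\]
Here $\Xi^+\le a\theta G_0$ over $U$. The divisor $\Xi^-$ is exceptional over $X\times X$ and does not contain the birational transform of $E$.

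Put $H=aD+\frac{4n}\eta L_1$. The sections of the multiples of $K_{W_0}+\Delta+\frac{4n}\eta L_1$ give sections of the multiples of $H-E$. Conversely, local sections over $U$ of the multiples of $H-E-a\theta G_0$ give local sections of this adjoint divisor. The divisor $H-E-a\theta G_0$ is semiample and big over $U$, because there it is equivalent to
\[
\bigl(a(1-\theta C_1)L_2-E\bigr)+a\theta(C_1L_2-G_0).
\]
By Corollary \ref{relative} we get a linear system in a multiple of $H$ whose normalized fixed part $G$ satisfies
\[
E\le G\le E+a\theta G_0\quad\text{over $U$.}
\]

Let $Z$ contain $\operatorname{Sing}X$ and the locus over which the model carrying $G_0$ differs from $X$. Remove $Z$ from $U$. Then $E$ and $G_0$ are disjoint over $U$. The divisor $H-a\theta G_0$ is semiample. Let $W$ resolve its linear system, our system, and their sum. We can choose $W$ as in (i). Put
\[
P=H-G,\qquad P'=H-\min(G,a\theta G_0).
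\]
These are the moving parts of our system and of the sum. They satisfy (ii).
\end{proof}

\section{The Hodge--Riemann inequality}\label{sec-hr}

\begin{lemma}\label{fourfold}
Let $V$ be a smooth projective fourfold, whose intersection form may be rescaled by a positive number. Let $\omega$ be an ample and $x$ a nef rational class with $x^3=0$ and $x^2\omega^2\ge c$. Put
\[
\mathcal A=\{\alpha\in N^1(V)\mid\alpha x^2\omega=\alpha x\omega^2=0\}.
\]
Let $\kappa,\beta\in H^4(V,\RR)$ be real combinations of algebraic classes such that:
\begin{enumerate}
\item $\kappa x^2=0$, $|\kappa^2|\le C$ and $|\kappa x\omega|\le C$;
\item $(\kappa\omega\alpha)^2\le-C\alpha^2\omega^2$ and $(\kappa x\alpha)^2\le-C\alpha^2x^2$ for all $\alpha\in\mathcal A$;
\item $\beta x=0$, and $\beta\omega\alpha=0$ for all $\alpha\in\mathcal A$ with $\alpha^2x^2=0$.
\end{enumerate}
Then $(\kappa\beta)^2\le C'\beta^2$, where $C'$ depends only on $c$ and $C$.
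\end{lemma}

\begin{proof}
Fix $t\in\RR$ and put $\xi=\kappa-t\beta$. For a large integer $R$ put $\omega_R=\omega+Rx$ and $Q(\alpha)=-\alpha^2\omega_R^2$. Write $\xi=\xi_0+\omega_R\gamma$, where $\xi_0$ is primitive. By the Lefschetz theorem on $(1,1)$-classes, $\gamma\in N^1(V)$. The Hodge--Riemann relations give $\xi_0^2\ge0$, so $\xi^2\ge-Q(\gamma)$.

We have $Q(x)<0$. By the Hodge index theorem, $Q$ is positive definite on its orthogonal complement $x^\perp$. Since $\gamma\omega_R^2=\xi\omega_R$, we obtain
\begin{equation}\label{sup}
-\xi^2\le\sup\{(\xi\omega_R\alpha)^2\mid\alpha\in x^\perp,\ Q(\alpha)=1\}.
\end{equation}

Now $x^\perp=\mathcal A\oplus\RR u$, where $u=\omega-(2R+x\omega^3/x^2\omega^2)x$. For $\alpha\in\mathcal A$, the Hodge index theorem shows that $\alpha^2\omega^2$, $\alpha^2x\omega$ and $\alpha^2x^2$ are $\le0$, and that the first form is definite. Thus
\[
Q(\alpha)\ge-\alpha^2\omega^2-R^2\alpha^2x^2,\qquad Q(u)=(3+o(1))R^2x^2\omega^2.
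\]
The cross term $\alpha u\omega_R^2=\alpha\omega^3$ does not depend on $R$. So the two summands are asymptotically orthogonal as $R\to\infty$.

By (ii) and (iii), for $\alpha\in\mathcal A$,
\[
|\xi\omega_R\alpha|\le|\kappa\omega\alpha|+R|\kappa x\alpha|+|t|\,|\beta\omega\alpha|
\le\bigl(2\sqrt C+O(1/R)\bigr)\sqrt{Q(\alpha)}.
\]
Here we use that $|\beta\omega\alpha|$ is at most a multiple of $\sqrt{-\alpha^2x^2}$, with a factor independent of $R$. By (i) and (iii), $|\xi\omega_Ru|\le(C+o(1))R$.

Letting $R\to\infty$ in \eqref{sup}, we get $\kappa^2-2t\kappa\beta+t^2\beta^2\ge-C''$, where $C''$ depends only on $c$ and $C$. This holds for all $t$, and the lemma follows.
\end{proof}

\begin{proposition}\label{compact}
Let $L$ be $\eta$-regular. Let $M_1,\dots,M_r\preceq8L$ be classes in the interior of the movable cone. Let $b_1,\dots,b_r\in N^1(X)$ satisfy
\[
b_iL^{n-1}=0,\qquad b_ib_jL^{n-2}=-\delta_{ij}.
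\]
Then $\sum_i|b_iM_iL^{n-2}|\le C\sqrt r$.
\end{proposition}

\begin{proof}
We may assume that the $M_i$ are rational. Changing the signs of the $b_i$, we may omit the absolute values. Take $W$ as in Proposition \ref{tube}, with projections $p,q\colon W\to X$.

\smallskip
\emph{Step 1.} Each $M_i$ is nef on a small modification of $X$. Let $\tilde M_i$ be the pull-back of this nef class to a common resolution. After enlarging $Z$, shrinking $U$ and blowing up, we may assume that the $\tilde M_i$ are defined on $W$ through $q$. They differ from $q^*M_i$ by divisors over $X\times Z$.

Choose a general point $x_0\in U$, remove it from $U$, and blow up $X\times\{x_0\}$ as well. Let $E_0$ be the resulting divisor. Put $e=P'-P$ and
\[
\omega=P+P'+L_1+L_2+(L_2-\delta E_0)+\omega'.
\]
Here $\omega'$ is a very small ample class, of the form a multiple of $L_1+L_2$ minus an exceptional divisor. All six summands are semiample, and $\omega\preceq C(L_1+L_2)$. So all intersection numbers of the summands are bounded.

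Over $U$, the divisors $E$ and $E_0$ are $\mathbb P^{n-1}$-bundles. They are disjoint from each other and from all other exceptional divisors. The class $\omega$ has degrees $t_1\approx1$ and $t_0\approx\delta$ on the lines in their fibres. Put
\[
e'=e/t_1^{n-1}-E_0/t_0^{n-1}.
\]

Let $S\subset X$ be a general complete intersection surface of multiples of $L$. It is smooth because $X$ is terminal, and $S\setminus U$ is finite. Cut $p^{-1}(S)$ with $n-2$ general members of a large multiple of $\omega$. We get a smooth fourfold $V$ with a fibration $p\colon V\to S$. We normalize intersection numbers as if $S$ had class $L^{n-2}$ and $V$ had class $L_1^{n-2}\omega^{n-2}$. Put $x=L_1|_V$ and $\kappa=\omega e'|_V$. Then $x^2\omega^2\ge(L^n)^2\ge c$.

By the Lefschetz theorem, $N^1(V)=N^1(p^{-1}(S))$. Since $h^1(\OO_X)=0$, this space is spanned by $p^*N^1(S)$, $q^*N^1(X)$, $E$, $E_0$, and prime divisors which lie over $S\setminus U$ or over $S\times Z$. We call the latter divisors \emph{residual}. Consider the map
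\[
\pi\colon N^1(V)\to N^1(S),\qquad \pi(\alpha)=p_*(\kappa\alpha).
\]
It can be computed over $S\cap U$, where $e=E$. The choice of $e'$ gives
\begin{equation}\label{pi}
\pi(q^*D)=D|_S,\qquad \pi(E_0)\in\RR\cdot L|_S.
\end{equation}
Moreover, $\pi$ vanishes on $p^*N^1(S)$ and on residual divisors. In particular, it vanishes on all divisors which are vertical over $S$.

\smallskip
\emph{Step 2.} We check (i) and (ii) of Lemma \ref{fourfold}. The class $\kappa$ has degree $1-1=0$ on a fibre, and the intersection numbers of $e'$, $x$, $\omega$ are bounded. This gives (i). The first inequality in (ii) is the Cauchy--Schwarz inequality for the form $-\alpha^2\omega^2$, which is positive definite on the hyperplane $\alpha x\omega^2=0$.

For the second inequality, write $\alpha\in\mathcal A$ as $q^*D+yE+y_0E_0$ plus classes killed by $\pi$. Then
\[
\kappa x\alpha=D\cdot L^{n-1}+y\,\kappa xe+y_0\,\kappa xE_0,
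\]
and the numbers $\kappa xe$, $\kappa xE_0$ are bounded. On a general fibre $W_s$ of $W\to X$ over $S$, the class $\alpha$ is $\omega$-primitive, and
\[
D\cdot L^{n-1}=\alpha L_2^{n-1},\qquad
-y\,t_1^{n-2}=\alpha e\,\omega^{n-2},\qquad
-y_0t_0^{n-2}=\alpha E_0\omega^{n-2}.
\]
Represent the summands of $\omega$ by semipositive forms, the last one being K\"ahler. Then $L_2$, $e$ and $E_0$ are represented by forms which are pointwise bounded with respect to $\omega$. The volume of $W_s$ is bounded. So the three numbers above are bounded by $C$ times the $L^2$-norm of the harmonic representative of $\alpha|_{W_s}$. The square of this norm is a fixed multiple of $-\alpha^2\omega^{n-2}\cdot W_s=-\alpha^2x^2/L^n$. This proves (ii).

\smallskip
\emph{Step 3.} Choose $y_i$ so that $\tilde M_i-y_iE_0$ is $\omega$-primitive on a general fibre. Since $M_i\preceq8L$, we have $|y_i|\le C$. By Zariski's lemma we can add a vertical divisor to get a class $\alpha_i$ with the following property: $\alpha_i\omega$ has degree $0$ on every component of the fibre of $V\to S$ over a general point of any curve in $S$. Put
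\[
\beta=\sum_ip^*(b_i|_S)\cdot\alpha_i.
\]
Then $\beta x=0$, and $\beta\omega\alpha=0$ for every vertical divisor $\alpha$.

Suppose that $\alpha\in\mathcal A$ and $\alpha^2x^2=0$. Then $\alpha$ is numerically trivial on a general fibre. This fibre has irregularity $0$, so $\alpha$ is the class of a vertical divisor. Thus (iii) of Lemma \ref{fourfold} holds.

Since $\tilde M_i$ is nef, we have
\[
\beta^2=-\sum_i\alpha_i^2\omega^{n-2}\cdot W_s\le\sum_iy_i^2t_0^{n-2}\le Cr.
\]
By \eqref{pi}, $\kappa\beta=\sum b_iM_iL^{n-2}$. It remains to apply Lemma \ref{fourfold}.
\end{proof}

\section{The main theorem: Case of a regular divisor}\label{sec-end}

By Lemma \ref{reduce} and Proposition \ref{dichotomy}, it is enough to prove the following.

\begin{proposition}
Let $X$ be as in \ref{setup}. If $X$ has an $\eta$-regular divisor $L$, then $\rho(X)\le C(n,\eta)$.
\end{proposition}

\begin{proof}
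Perturbing $L$ and halving $\eta$, we may assume that $L$ lies on no wall of the chamber decomposition. On the hyperplane $\{D\mid DL^{n-1}=0\}$ consider the norm
\[
\|D\|=\inf\{t\mid-tL\preceq D\preceq tL\}.
\]

\emph{Step 1.} By \ref{regular} and Lemma \ref{move} there is a constant $0<t_*<1/4$ such that $L/2+t_*G$ lies in the closed movable cone for every pseudoeffective class $G$ with $GL^{n-1}\le2$. Let $\|D\|\le t_*$. Taking $G=L+D/t_*$, we see that $L+D-L/4$ lies in the interior of the movable cone.

By \eqref{KT}, $\vol(L+D)\le L^n<2$. Therefore a general rational class $L'$ close to $L+D$ is ample and $\eta/4$-regular on a small modification $X'$. Moreover, $L+D'\preceq2L\preceq8L'$ whenever $\|D'\|\le t_*$.

\smallskip
\emph{Step 2.} Fix an integer $r\ge2$. Suppose that $\rho(X)$ is large enough in terms of $r$. By Dvoretzky's theorem \cite{MS}, our hyperplane has an $r$-dimensional subspace with a Euclidean norm such that $|D|/2\le\|D\|\le|D|$. On the ball $|D|\le t_*$ in this subspace put
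\[
f(D)=\log\bigl(\vol(L+D)/L^n\bigr)\le0.
\]

We claim that if $|D|=t_*$, then $f(D)\le-c$ or $f(-D)\le-c$. Indeed, after a change of sign we may assume that $L+3D/t_*$ is not pseudoeffective. Then neither is $L+D-(1-t_*/3)L$. Recall Diskant's inequality \cite[Theorem F]{BFJ}. If $P$ and $L$ are nef and big, and $s$ is the largest number such that $sL\preceq P$, then
\[
(P^{n-1}L)^{\frac n{n-1}}-P^n(L^n)^{\frac1{n-1}}
\ge\bigl((P^{n-1}L)^{\frac1{n-1}}-s(L^n)^{\frac1{n-1}}\bigr)^n.
\]
Let $P$ be the pull-back of $L+D$ from its ample model to a common resolution. Then $s\le1-t_*/3$ and $PL^{n-1}=L^n$. By log-concavity, $P^n\le P^{n-1}L\le L^n$. So $P^n/L^n$ is bounded away from $1$. This proves the claim.

Thus $f(0)=0$, and the mean of $f$ on the sphere $|D|=t_*$ is at most $-c$. The function $f$ is $C^1$ and piecewise smooth. If its Laplacian is $\ge-K$ almost everywhere, then $f+K|D|^2/2r$ is subharmonic, and so $K\ge cr$. Hence the Laplacian is $\le-cr$ at some point $D$ such that $L+D$ is inside a chamber.

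\smallskip
\emph{Step 3.} Take $L'$ and $X'$ as in Step 1, with $L'$ very close to this class $L+D$, and put $v=L'^n$. For a class $D'$ on $X'$ write $D'=D'_0+yL'$ with $D'_0L'^{\,n-1}=0$, and put $Q(D')=-D_0'^{\,2}L'^{\,n-2}\ge0$. The second derivative of $-\log\vol$ at $L'$ in the direction $D'$ is
\[
n(n-1)Q(D')/v+ny^2.
\]
On our subspace $y$ is a linear form with $|y|\le C|D'|$. So the second term has bounded trace. Choose an orthogonal basis $D_1,\dots,D_r$ of vectors of length $t_*$ which diagonalizes $Q$. By Step 2,
\[
\sum Q(D_i)\ge cr-C.
\]

Discard the $D_i$ with $Q(D_i)=0$, and put $b_i=(D_i)_0/\sqrt{Q(D_i)}$. Apply Proposition \ref{compact} to $L'$, once with $M_i=L+D_i$ and once with $M_i=L$. Subtracting, we obtain $\sum\sqrt{Q(D_i)}\le C\sqrt r$. The same argument for a single index gives $Q(D_i)\le C$. Therefore
\[
cr-C\le\sum Q(D_i)\le C\sqrt r.
\]
This is impossible if $r$ is large in terms of $n$ and $\eta$. Hence $\rho(X)$ is bounded.
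\end{proof}

Theorems \ref{main} and \ref{main0} are proved.

\end{document}
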